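\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\hphi}{\widehat\phi}
\newcommand{\foh}{\tfrac12}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sumb}{\sideset{}{^\flat}\sum}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rek}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Ratios Conjecture for even and odd newforms]{The $L$-functions Ratios Conjecture for even and odd newforms, on average over the level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
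Miller and Montague showed under GRH that the Ratios Conjecture gives the 1-level density of the even, and of the odd, newforms of prime level with a power saving, when the Fourier transform of the test function is supported in $(-2,2)$. By averaging over squarefree levels, Chandee, Li and Milinovich obtained the main term for support in $(-3,3)$. We prove that, on average over squarefree levels, the whole prediction holds with a power saving for support in $(-11/3,11/3)$. We assume GRH for automorphic $L$-functions of degree at most three. The result holds in every even weight, with or without harmonic weights, and implies that at least $74.5\%$ of the even $L$-functions do not vanish at the central point. The proof expresses the Bessel--Kloosterman terms that carry the sign of the functional equation through Fourier coefficients of automorphic functions on $\GL(3)$ of small norm.
\end{abstract}

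\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

The Ratios Conjecture of Conrey, Farmer and Zirnbauer \cite{CFZ} predicts the average of a quotient of $L$-functions over a family. By the argument principle it also predicts statistics of zeros \cite{CS}, including arithmetic lower order terms that are absent from the random matrix models of Katz and Sarnak \cite{KS}. The 1-level density is a standard test of these predictions. The larger the support allowed for the Fourier transform of the test function, the stronger the test.

Fix an even $k\ge2$. For squarefree $N$, let $H_k^\star(N)$ be the set of newforms of weight $k$ and level $N$. Their $L$-functions $L(s,f)=\sum\lambda_f(n)n^{-s}$ satisfy
\begin{equation}\label{eq:fe}
L(s,f)=\epsilon_f\cX_N(s)L(1-s,f),\qquad
\cX_N(s)=\Big(\frac{\sqrt N}{2\pi}\Big)^{1-2s}\frac{\Gamma(1-s+\frac{k-1}2)}{\Gamma(s+\frac{k-1}2)} .
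\end{equation}
Let $H_k^\pm(N)$ be the subset with $\epsilon_f=\pm1$. We treat harmonic weights ($\iota=0$) and constant weights ($\iota=1$) together, by putting
\[
w_f=\omega_f:=\frac{\Gamma(k-1)}{(4\pi)^{k-1}(f,f)_N}\quad\text{if }\iota=0,\qquad
w_f=\frac{12}{(k-1)N}\quad\text{if }\iota=1 .
\]
Let $\phi$ be an even Schwartz function with $\hphi$ compactly supported. The 1-level density is
\[
D_N^\pm(\phi)=2\sum_{f\in H_k^\pm(N)}w_f\sum_{\gamma_f}\phi\Big(\gamma_f\frac{\log R}{2\pi}\Big),
\]
where $\foh+i\gamma_f$ runs over the non-trivial zeros of $L(s,f)$. We take $X<N\le2X$, and $R$ is either $X$ or a fixed multiple of $N$.

Under the Riemann Hypothesis for the relevant $L$-functions, Iwaniec, Luo and Sarnak \cite{ILS} found the main term of $D_N^\pm(\phi)$ for support in $(-2,2)$. Miller \cite{Mi} verified the Ratios prediction in this range for the whole family $H_k^\star(N)$ with $N$ prime. Miller and Montague \cite{MM} did so for each sign, with harmonic weights and error $O(N^{-1/2+\epsilon}+N^{\sigma/2-1+\epsilon})$ for support in $(-\sigma,\sigma)\subseteq(-2,2)$. See \cite{DFS,CDFMS} for unconditional results on the whole family.

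Larger support has been reached by averaging over the level. For $k\ge4$, Baluyot, Chandee and Li \cite{BCL} obtained the main term for the whole family with support in $(-4,4)$. For the families of constant sign, Chandee, Li and Milinovich \cite{CLM} obtained it for support in $(-3,3)$, with $k\ge4$, constant weights and squarefree levels. They describe $3$ as a natural barrier, and suggest that a Kuznetsov formula on $\GL(3)$ might lead further.

\subsection{The Ratios Conjecture's Recipe}

For our families the recipe has three steps.
\begin{enumerate}
\item Replace the numerator by the two sums of its approximate functional equation, and the reciprocal of the denominator by its Dirichlet series.
\item Average over the family, keep only the diagonal terms, and complete the sums.
\item Differentiate, and integrate against the test function.
\end{enumerate}
Put $\varrho_p=(1-p^{-2-\alpha-\gamma})/(1-p^{-2-2\alpha})$ and
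\begin{equation}\label{eq:Q}
\cQ_N(\alpha,\gamma)=\frac{\varphi(N)}N\prod_{p\mid N}\varrho_p\prod_{p\nmid N}\Big(\frac1{p^{1+2\gamma}}+\Big(1-\frac1{p^{1+\alpha+\gamma}}\Big)\varrho_p^{\,\iota}\Big),
\end{equation}
continued analytically as in Lemma \ref{lem:Q}. The first two steps predict that the sum of $2w_fL(\foh+\alpha,f)/L(\foh+\gamma,f)$ over $H_k^\pm(N)$ is close to
\[
\cQ_N^\pm(\alpha,\gamma)=\cQ_N(\alpha,\gamma)\pm\cX_N(\foh+\alpha)\cQ_N(-\alpha,\gamma).
\]
The third predicts that $D_N^\pm(\phi)$ is close to
\begin{equation}\label{eq:pred}
\mathcal D_N^\pm(\phi)=\frac1{2\pi i}\int_{(\kappa)}\Big(2\,\partial_\alpha\cQ_N^\pm(r,r)-\frac{\varphi(N)}N\frac{\cX_N'}{\cX_N}(\foh+r)\Big)\phi\Big(\frac{r\log R}{2\pi i}\Big)dr,
\end{equation}
where $0<\kappa<1/8$ is arbitrary. The derivative is written out in \eqref{eq:deriv}. For prime $N$ and $\iota=0$, the Euler products are those of \cite{MM} except for the factor at $N$.

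\subsection{Main Results}

Throughout, \emph{GRH} means that $L(s,\pi)\neq0$ for $\Re s>1/2$, for every unitary cuspidal automorphic representation $\pi$ of $\GL(n)$ over $\mathbb Q$ with $n\le3$. A flat on a sum restricts it to squarefree integers.

\begin{thm}\label{thm:main}
Assume GRH. If $\hphi$ is supported in $(-11/3,11/3)$, then there is $\eta>0$ such that, for each sign and each choice of weights,
\[
\sumb_{X<N\le2X}D_N^\pm(\phi)=\sumb_{X<N\le2X}\mathcal D_N^\pm(\phi)+O(X^{1-\eta}).
\]
The sum of the two formulas holds for support in $(-4,4)$.
\end{thm}

\begin{cor}\label{cor:main}
Assume GRH. If $\hphi$ is supported in $(-11/3,11/3)$, then
\[
\lim_{X\to\infty}\frac{\sum^\flat_{X<N\le2X}D_N^\pm(\phi)}{\sum^\flat_{X<N\le2X}\sum_{f\in H_k^\pm(N)}2w_f}
=\hphi(0)+\frac{\phi(0)}2\mp\int_1^\infty\hphi(u)\,du,
\]
which is the Katz--Sarnak prediction for $\mathrm{SO(even)}$ and $\mathrm{SO(odd)}$ respectively. Among the forms of squarefree level in $(X,2X]$, counted with the weights $w_f$, a proportion at least $\frac{361}{484}-o(1)$ of the even forms have $L(\foh,f)\ne0$, and a proportion at least $\frac{475}{484}-o(1)$ of the odd forms have $L'(\foh,f)\neq0$.
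\end{cor}

These proportions are $0.7458\ldots$ and $0.9814\ldots$; those of \cite{CLM} are $0.6981\ldots$ and $0.9784\ldots$. We deduce both results from an asymptotic formula for the ratios themselves.

\begin{thm}\label{thm:ratios}
Assume GRH. Fix $\delta>0$, and then fix $\kappa>0$ sufficiently small. Uniformly for $\Re\gamma=\kappa$, $|\Re\alpha|\le\kappa+1/\log X$, $|\Im\alpha|,|\Im\gamma|\le2X^\kappa$ and $X\le X'\le2X$,
\[
\sumb_{X<N\le X'}\Big(\sum_{f\in H_k^\star(N)}w_f\frac{L(\foh+\alpha,f)}{L(\foh+\gamma,f)}-\cQ_N(\alpha,\gamma)\Big)\ll X^{1-(\frac{10}3-\delta)\kappa-\frac23\Re\alpha}.
\]
\end{thm}

\begin{rek}
One would like the range $(-4,4)$ for each sign, and we do not reach it. Our saving $\eta$ is small, and we prove nothing new for a single level. Unlike \cite{BCL,CLM}, we use GRH for general cusp forms on $\GL(3)$.
\end{rek}

\subsection{Discussion}

The difficulty lies in the terms that carry $\epsilon_f$. The Petersson formula turns them into
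\[
\sum_{N\asymp X}\ \sum_{n\asymp P}\frac{a(n)}{\sqrt n}\sum_{(c,N)=1}\frac{S(n\overline N,1;c)}{c\sqrt N}J_{k-1}\Big(\frac{4\pi\sqrt n}{c\sqrt N}\Big),
\]
and we need to know this sum up to $O(X^{1-\eta})$. The typical modulus is $B=\sqrt{P/X}$. Expanding in Dirichlet characters and using GRH gives an error of about $B$, which requires $P<X^3$. In the critical range we obtain $B^{3/4}$, which requires only $P<X^{11/3}$.

We view the sum over $N$ and $c$ as a sum over matrices in $\SL_3(\Z)$ with bottom row $(0,c,N)$. They lie in the Bruhat cell that gives rise to hyper-Kloosterman sums in the work of Bump, Friedberg and Goldfeld \cite{BFG}. Buttcane \cite{Bu} has given a spectral formula for this cell in terms of forms of level one. We instead detect the zero entry by the divisor identity of Duke, Friedlander and Iwaniec \cite{DFI}, with moduli $q\ll\sqrt B$. That $q$ divides this entry means that a point lies on a line in $\mathbb P^2(\Z/q\Z)$. Two lines usually meet in one point, and so the condition costs only $\sqrt q\ll B^{1/4}$ in $L^2$ norm. The normalization accounts for the other factor $B^{1/2}$. The argument uses unfolding and bounds for Hecke operators, and needs no explicit Kuznetsov formula on $\GL(3)$.

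Working with ratios also helps in the proof. A sum of Hecke eigenvalues over primes is large on the Eisenstein spectrum, but a sum against the M\"obius function is small. The functional equation lets us assume that, in the terms carrying $\epsilon_f$, the sum from the numerator has length at most $X^{1/3}$. The other terms are treated by the switch to the complementary level introduced in \cite{BCL}.

In \S\ref{sec:ratios} we derive the prediction, and deduce Theorem \ref{thm:main} and Corollary \ref{cor:main} from Theorem \ref{thm:ratios}. We prove Theorem \ref{thm:ratios} in \S\ref{sec:NT}.

\section{The Ratios Conjecture}\label{sec:ratios}

\subsection{Preliminaries}

We assume GRH from now on. We write $e(x)=e^{2\pi ix}$ and $\tau$ for the divisor function, and a tilde on a function denotes its Mellin transform. Implied constants may depend on $k$, $\phi$, $\epsilon$ and other fixed parameters. Fix a smooth non-increasing $V$ with $V=1$ on $[0,1]$ and $V=0$ on $[2,\infty)$, and let $W(x)=V(x)-V(2x)$.

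By \cite[Lemma 2.5 and \S3]{ILS},
\begin{equation}\label{eq:weights}
w_f=\omega_f\Big(\frac{L(1,\sym^2f)}{\zeta(2)}\Big)^{\iota},\qquad
L(s,\sym^2f)=\sum_{(j,N)=1}\sum_{h\ge1}\frac{\lambda_f(h^2)}{(hj^2)^s}.
\end{equation}
The form $f$ is not dihedral, so $\sym^2f$ is cuspidal on $\GL(3)$ \cite{GJ}. Thus $L(s,f)^{\pm1}$ and $L(s,\sym^2f)$ are $O((N|s|)^\epsilon)$ for $\Re s\ge\foh+\epsilon$; see Appendix \ref{ap:GRH}. We also have $\sum_f\omega_f\ll1$.

\subsection{The Ratios Conjecture's Prediction}

Consider the algebra with basis $\lambda(n)$, $n\ge1$, and multiplication
\begin{equation}\label{eq:hecke}
\lambda(m)\lambda(n)=\sum_{d\mid(m,n),\ (d,N)=1}\lambda(mn/d^2).
\end{equation}
Define a linear functional on it by
\[
\EE_N\lambda(n)=\begin{cases}\dfrac{\varphi(N)}{N\sqrt n}&\text{if $n$ is a square and $n\mid N^\infty$,}\\[1ex] 0&\text{otherwise.}\end{cases}
\]
By Lemma \ref{lem:new}, this is the diagonal term of $\sum_f\omega_f\lambda_f(n)$. We apply $\EE_N$ term by term to Dirichlet series, omitting $f$ from the notation.

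\begin{lem}\label{lem:Q}
When the real parts of $\alpha,\gamma,s$ are large, let
\[
\cQ_N(\alpha,\gamma;s)=\EE_N\Big[\Big(\frac{L(s,\sym^2)}{\zeta(2)}\Big)^\iota\frac{L(\foh+\alpha)}{L(\foh+\gamma)}\Big].
\]
This is $\zeta(2s)^\iota\zeta(1+2\gamma)/\zeta(1+\alpha+\gamma)$ times an Euler product which converges absolutely and is $O(N^\epsilon)$ for $\Re s\ge\frac12$, $\Re\alpha\ge-\frac18$, $\Re\gamma\ge0$. Its value at $s=1$ is \eqref{eq:Q}.
\end{lem}

\begin{proof}
Put $x=p^{-1/2-\alpha}$ and $y=p^{-1/2-\gamma}$. For $p\nmid N$ the local factor of the ratio is
\[
1+y^2-xy+(x-y)(1-xy)\sum_{j\ge1}x^{j-1}\lambda(p^j),
\]
and the coefficient of $\lambda(1)$ in $\lambda(p^i)\lambda(p^j)$ is $1_{i=j}$. Apart from the global factor $\zeta(2)^{-\iota}\varphi(N)/N$, the local factors of $\cQ_N(\alpha,\gamma;s)$ are therefore
\[
(1-p^{-2s})^{-\iota}\Big(y^2+(1-xy)\Big(\frac{p^s-xy}{p^s-x^2}\Big)^\iota\Big)\quad(p\nmid N),\qquad
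(1-p^{-1-s})^{-\iota}\,\frac{p-xy}{p-x^2}\quad(p\mid N).
\]
After division by the zeta factors these are $1+O(p^{-5/4})$ and $O(1)$ in the stated region. Setting $s=1$ gives \eqref{eq:Q}.
\end{proof}

In particular $\cQ_N(r,r)=\varphi(N)/N$ and $\cQ_N(-r,r)=0$. Differentiation gives
\begin{equation}\label{eq:deriv}
\partial_\alpha\cQ_N^\pm(r,r)=\frac{\varphi(N)}N\Big(\mathcal P_N(2r)\mp\cX_N(\foh+r)\chi_N(2r)\Big),
\end{equation}
where
\begin{align*}
\mathcal P_N(s)&=\sum_{p\nmid N}\Big(\frac1{p^{1+s}}-\iota\,\frac{1-p^{-1-s}}{p^{2+s}-1}\Big)\log p-\sum_{p\mid N}\frac{\log p}{p^{2+s}-1},\\
\chi_N(s)&=\prod_{p\mid N}\frac{1+p^{-1}}{1-p^{s-2}}\prod_{p\nmid N}\Big(\Big(\frac{1-p^{-2}}{1-p^{s-2}}\Big)^\iota+\frac1{(p-1)p^s}\Big).
\end{align*}

\subsection{The 1-level density from the Ratios Conjecture}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:ratios}]
Let $\hphi$ be supported in $[-\sigma,\sigma]$, and put
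\[
g_N(r)=\phi\Big(\frac{r\log R}{2\pi i}\Big)=\int\hphi(u)R^{ru}\,du .
\]
On $\Re r=\kappa$, both $g_N$ and $N\partial_Ng_N$ are $O_A(X^{\sigma\kappa}(1+|r|)^{-A})$ for every $A$. Let $\mathcal R_N(\alpha,\gamma)$ be the sum over $f$ in Theorem \ref{thm:ratios}. By \eqref{eq:fe},
\begin{equation}\label{eq:Rpm}
\mathcal R_N^\pm(\alpha,\gamma):=\sum_{f\in H_k^\pm(N)}2w_f\frac{L(\foh+\alpha,f)}{L(\foh+\gamma,f)}=\mathcal R_N(\alpha,\gamma)\pm\cX_N(\foh+\alpha)\mathcal R_N(-\alpha,\gamma).
\end{equation}
The argument principle and \eqref{eq:fe} give
\[
D_N^\pm(\phi)=\frac1{2\pi i}\int_{(\kappa)}\Big(2\,\partial_\alpha\mathcal R_N^\pm(r,r)-\mathcal R_N^\pm(r,r)\frac{\cX_N'}{\cX_N}(\foh+r)\Big)g_N(r)\,dr .
\]
Here and in \eqref{eq:pred}, the range $|\Im r|>X^\kappa$ is negligible. In the remaining range, compute $\partial_\alpha$ by Cauchy's formula on $|\alpha-r|=1/\log X$, and apply Theorem \ref{thm:ratios} with partial summation in $N$. The two terms of \eqref{eq:Rpm} give the errors
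\[
X^{\sigma\kappa}X^{1-(4-\delta)\kappa}\log X\qquad\text{and}\qquad X^{(\sigma-1)\kappa}X^{1-(8/3-\delta)\kappa}\log X .
\]
For small $\delta$, the first saves a power of $X$ if $\sigma<4$, and the second if $\sigma<11/3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Taking $\alpha=\gamma=\kappa$ in \eqref{eq:Rpm} shows that the denominator is asymptotic to $\sum^\flat\varphi(N)/N\asymp X$. For $0\le\Re s\le1/4$ we have
\[
\mathcal P_N(s)=-\frac{\zeta'}\zeta(1+s)+O(\log\log N),\qquad \chi_N(s)=\zeta(1+s)h_N(s),
\]
where the Euler product shows that $h_N(0)=1$ and $h_N'(s)\ll(\log\log N)^{O(1)}$. Put $r=z/\log R$ in \eqref{eq:pred}, with $\Re z=1$. By dominated convergence,
\[
\frac N{\varphi(N)}\mathcal D_N^\pm(\phi)\to\frac1{2\pi i}\int_{(1)}\Big(1+\frac{1\mp e^{-z}}z\Big)\phi\Big(\frac z{2\pi i}\Big)dz=\hphi(0)+\int_0^\infty\hphi\mp\int_1^\infty\hphi .
\]
This is the first claim. Now let $\phi\ge0$ approximate $(\sin\pi vx/\pi vx)^2$ with $v=11/3$. The average order of vanishing at $\foh$ is then at most $2/v-1/(2v^2)+o(1)$ for even forms, and at most $1+1/(2v^2)+o(1)$ for odd forms. By parity, the two proportions are asymptotically at least $(1-1/(2v))^2$ and $1-1/(4v^2)$.
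\end{proof}

\section{Number Theory}\label{sec:NT}

\subsection{The sums to be estimated}

Let $M,Y\ge1/2$. We call a sequence \emph{admissible of type $(M,Y)$} if it has the form
\[
a(n)=\sum_{m\ell=n,\ (m,d_0)=1}\mu(m)m^{it}W_1(m/M)\,b(\ell),
\]
where $t\in\R$, the function $W_1$ is smooth and supported in $[\frac12,2]$ with $\|W_1\|_{C^2}\ll1$, and $|b|\le1$ is supported in $[Y/2,2Y]$. In this section $d_0$, $M$, $Y$ and all levels are at most a fixed power of $X$. The symbol $\lessapprox$ means $\ll$ up to a factor $(X(1+|t|))^\epsilon$.

The sequences $a(n)n^{iv}$ and $a(n/r)$ are admissible of types $(M,Y)$ and $(M,rY)$. The sequence $a(rn)$ is a sum of at most $\tau(r)$ admissible sequences of types $(M/r_1,Yr_1/r)$, as one sees by fixing $r_1=(m,r)$.

\begin{prop}\label{prop:key}
For each $\delta>0$ there is $\eta>0$ with the following property. Let $a$ be admissible of type $(M,Y)$ with $|t|\le X$, let $d\le X^{O(1)}$, and let $X\le X'\le2X$. Suppose that either
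\[
\nu=0,\quad MY\le X^{4-\delta},\quad Y\le X^{3/4},\qquad\text{or}\qquad \nu=1,\quad MY\le X^{11/3-\delta},\quad Y\le X^{1/3}.
\]
Then
\[
\sumb_{\substack{X<N\le X'\\(N,d)=1}}\ \sum_n\frac{a(n)}{\sqrt n}\Big(\sum_{f\in H_k^\star(N)}\omega_f\epsilon_f^\nu\lambda_f(n)-1_{\nu=0}\,\EE_N\lambda(n)\Big)\ll X^{1-\eta}.
\]
\end{prop}

We shall reduce this to bounds for sums of Kloosterman sums. For any $N\ge1$, put
\[
K_N^0(n;\psi)=\sum_{N\mid c}\frac{S(n,1;c)}c\psi\Big(\frac{4\pi\sqrt n}c\Big),\qquad
K_N^1(n;\psi)=\sum_{(c,N)=1}\frac{S(n\overline N,1;c)}{c\sqrt N}\psi\Big(\frac{4\pi\sqrt n}{c\sqrt N}\Big).
\]
Let $\eta_0>0$ be small and fixed, and let $X^{\eta_0}\le Z\le X^{2\eta_0}$. Exponents in $Z^{O(1)}$ never depend on $\eta_0$, and such factors absorb $X^\epsilon$. Put $J^\sharp(x)=J_{k-1}(x)V(4\pi/(xZ))$.

\begin{prop}\label{prop:geom}
Let $a$ be admissible of type $(M,Y)$ with $|t|\le X$. Let $s\le Z$ be a positive integer, and let $\Psi$ be supported in $[\frac12,3]$ with $\Psi^{(j)}\ll_jZ^j$. Put
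\[
\Sigma^\nu=\sum_{s\mid N}\Psi\Big(\frac NX\Big)\sum_n\frac{a(n)}{\sqrt n}K_N^\nu(n;J^\sharp),\qquad B_0=\frac{\sqrt{MY}}X,\qquad B=\sqrt{\frac{MY}X}.
\]
Then
\begin{align}
\Sigma^0&\ll Z^{O(1)}\big(B_0+\sqrt{B_0Y}\big),\label{eq:S0}\\
\Sigma^1&\ll Z^{O(1)}\big((B+X)^{3/4}+(B+X)\sqrt{Y/X}\big).\label{eq:S1}
\end{align}
\end{prop}

\subsection{Estimates on $\GL(2)$}

We recall the Kuznetsov formula and the spectral large sieve \cite[Theorems 1 and 2]{DI}. Let $\varpi$ run over orthonormal bases of the holomorphic cusp forms of all even weights $l$, the Maass cusp forms and the Eisenstein series for $\Gamma_0(N)$. Let $t_\varpi$ be $l-1$ in the first case and the spectral parameter otherwise. With suitably normalized Fourier coefficients $\rho_0,\rho_1$ at the cusps $\infty,0$, we have, for $\psi\in C_c^\infty(0,\infty)$ and $K\ge1$,
\begin{gather}
K_N^\nu(n;\psi)=\int\check\psi(\varpi)\rho_0(\varpi,n)\overline{\rho_\nu(\varpi,1)}\,d\varpi,\qquad\check\psi(\varpi)=\int_0^\infty\mathcal J_\varpi(x)\psi(x)\frac{dx}x,\label{eq:kuz}\\
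\int_{|t_\varpi|\le K}\Big|\sum_{y/2\le n\le2y}z_n\rho_\nu(\varpi,n)\Big|^2d\varpi\ll\Big(K^2+\frac{y^{1+\epsilon}}N\Big)\sum_n|z_n|^2 .\label{eq:ls}
\end{gather}
Up to a bounded constant factor, $\mathcal J_\varpi$ is $J_{l-1}$ or $(J_{2it_\varpi}-J_{-2it_\varpi})/\sinh\pi t_\varpi$. We choose the bases to consist of eigenfunctions of $T_p$ for all $p\nmid N$, with eigenvalues $\lambda_\varpi(p)$. For Eisenstein series this is a unitary change of basis, and $\lambda_\varpi(p)=\chi(p)p^{it_\varpi}+\overline\chi(p)p^{-it_\varpi}$ for a character $\chi$ modulo $N$ \cite{Yo}.

\begin{lem}\label{lem:gl2}
Let $a$ be admissible of type $(M,Y)$. Then
\begin{equation}\label{eq:lsmu}
\int_{|t_\varpi|\le K}\Big|\sum_n\frac{a(n)}{\sqrt n}\rho_0(\varpi,n)\Big|^2d\varpi\lessapprox K^\epsilon\Big(K^2+\frac YN\Big).
\end{equation}
If $\psi(x)=J_{k-1}(x)w(x/\xi)$, where $0<\xi\le X^{O(1)}$ and $w$ is smooth with support in a fixed compact subset of $(0,\infty)$, then
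\begin{equation}\label{eq:gl2}
\sum_n\frac{a(n)}{\sqrt n}K_N^\nu(n;\psi)\lessapprox\|w\|_{C^4}\min(1,\xi^{1/2})\Big(1+\xi+\frac YN\Big)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
For $(m,N)=1$ we have $\rho_0(\varpi,mn)=\sum_{d\mid(m,n)}\mu(d)\lambda_\varpi(m/d)\rho_0(\varpi,n/d)$. Separating $m_0=(m,N)$ in the definition of $a$, we bound the inner sum in \eqref{eq:lsmu} by
\[
\sum_{m_0\mid N}\sum_{d\le2Y}\frac1d\,\Big|\sum_{(m,d_0dN)=1}\frac{\mu(m)\lambda_\varpi(m)}{m^{1/2-it}}W_1\Big(\frac{m_0dm}M\Big)\Big|\,\Big|\sum_\ell\frac{b(d\ell)\rho_0(\varpi,m_0\ell)}{\sqrt{m_0\ell}}\Big|.
\]
The sum over $m$ is $\lessapprox K^\epsilon$ by Lemma \ref{lem:GRH}. By \eqref{eq:ls}, the square of the last factor has integral $\lessapprox m_0^{-1}(K^2+m_0Y/N)$. This proves \eqref{eq:lsmu}.

Next we claim that $\mathcal J_\varpi(x)\ll1+x^{-1/2}$. This is clear for $J_{l-1}$. The other kernel is a constant multiple of $\int_0^\infty\cos(x\cosh u)\cos(2t_\varpi u)\,du$ \cite[\S6.21]{Wa}, and $|\Im t_\varpi|\le1/4$ by Selberg's bound. Estimate the range $u\le\log(2+2/x)$ trivially. On the rest, use the second derivative test if $t_\varpi$ is real and the first derivative test otherwise. The claim follows.

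The operator $\mathsf D=(x\partial_x)^2+x^2$ is self-adjoint for $dx/x$, and $\mathcal J_\varpi$ is an eigenfunction with eigenvalue of size $|t_\varpi|^2$. Suppose $\|w\|_{C^4}=1$. For $j\le2$,
\[
\mathsf D^j\psi\ll\min(\xi,\xi^{-1/2})(1+\xi)^j .
\]
For $\xi\le1$ this follows from the power series. For $\xi\ge1$, write $J_{k-1}(x)=\sum_\pm e^{\pm ix}h_\pm(x)$ with $h_\pm^{(j)}\ll x^{-1/2-j}$, and use $\mathsf D(e^{\pm ix}h)=e^{\pm ix}((x\partial_x)^2h\pm ix(2x\partial_x+1)h)$. Hence
\[
\check\psi(\varpi)\ll\min(\xi^{1/2},\xi^{-1/2})\Big(1+\frac{|t_\varpi|^2}{1+\xi}\Big)^{-2}.
\]
Insert this in \eqref{eq:kuz}. Cauchy's inequality on dyadic ranges of $1+|t_\varpi|$, with \eqref{eq:ls} and \eqref{eq:lsmu}, gives \eqref{eq:gl2}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:S0}]
Write $c=jN$ and fix $j$, as in \cite{BCL}. Then $c$ runs over the multiples of $js$, and $x=4\pi\sqrt n/c\asymp B_0/j$. The support of $J^\sharp$ forces $j\ll ZB_0$. Insert a redundant smooth cutoff to $x\asymp B_0/j$, and separate $n$ from $x$ in $\Psi(N/X)=\Psi(4\pi\sqrt n/(jXx))$ by Mellin inversion. By \eqref{eq:gl2} at level $js$,
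\[
\Sigma^0\ll Z^{O(1)}\sum_{j\ll ZB_0}\Big(1+\frac{B_0+Y}j\Big)^{1/2}\ll Z^{O(1)}\big(B_0+\sqrt{B_0Y}\big).\qedhere
\]
\end{proof}

\subsection{Estimates on $\GL(3)$}

Let $G=\SL_3(\R)$, with a fixed Haar measure, and let $\Gamma=\SL_3(\Z)$. In this subsection and the next, $\gamma$ denotes an element of $\Gamma$, and $\Gamma_0(q)$ is the subgroup with bottom row congruent to $(0,0,*)$ modulo $q$. We write $\|E\|^2=\int_{\Gamma_0(q)\backslash G}|E|^2$, without dividing by the volume. Put
\[
u(x)=u(x_1,x_2,x_3)=\begin{pmatrix}1&x_1&x_3\\0&1&x_2\\0&0&1\end{pmatrix},\qquad t_y=y^{-1/3}\diag(y,1,1),
\]
and let $U$ be the group of all $u(x)$. For $E\in L^2(\Gamma_0(q)\backslash G)$ define the Fourier coefficients
\[
A_E(n;g)=n\int_{[0,1]^3}E(u(x)t_n^{-1}g)\,e(-nx_1-x_2)\,dx .
\]
The next lemma is a large sieve inequality in dual form (compare \cite{Ve}). Its proof is the Rankin--Selberg unfolding.

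\begin{lem}\label{lem:RS}
For a fixed compact $\Omega\subset G$ and $y\ge1/2$,
\[
\int_\Omega\ \sum_{y/2\le n\le2y}|A_E(n;g)|^2\,dg\ll\Big(1+\frac yq\Big)\|E\|^2 .
\]
\end{lem}

\begin{proof}
Let $E'(g)=\int_{[0,1]^2}E(u(0,x_2,x_3)g)e(-x_2)\,dx_2dx_3$. There is a fixed compact $\Omega'$ with $t_n^{-1}\Omega\subset t_y^{-1}\Omega'$ for all $n$ in the sum. By Bessel's inequality in $x_1$, the left side is
\[
\ll y^2\int_{\Omega'}\int_{[0,1]^3}|E'(u(x)t_y^{-1}g)|^2\,dx\,dg\ll\int_{U(\Z)\backslash Ut_y^{-1}\Omega'}|E'(g)|^2\,dg .
\]
The second step holds because conjugation by $t_y$ multiplies the measure on $U$ by $y^2$.

Let $\Gamma_P\subset\Gamma$ be the subgroup with bottom row $(0,0,1)$. The set $\mathcal S=\Gamma_PUt_y^{-1}\Omega'$ is left invariant under $\Gamma_P$ and under all $u(0,x_2,x_3)$. As $\gamma$ runs over $U(\Z)\backslash\Gamma_P$, the numbers $E'(\gamma g)$ are Fourier coefficients of $E(u(0,x_2,x_3)g)$ at distinct frequencies. A second use of Bessel's inequality bounds our integral by
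\[
\int_{\Gamma_P\backslash\mathcal S}|E|^2\le\|E\|^2\sup_g\#\{\gamma\in\Gamma_P\backslash\Gamma_0(q):\gamma g\in\mathcal S\}.
\]
We may assume $g\in u(x)t_y^{-1}\Omega'$. The coset of $\gamma$ is determined by its bottom row. If $\gamma g\in\mathcal S$, then the bottom row of $\gamma g$ is $O(y^{1/3})$, which means that
\[
\gamma_{31}\ll y,\qquad\gamma_{31}x_1+\gamma_{32}\ll1,\qquad\gamma_{31}x_3+\gamma_{32}x_2+\gamma_{33}\ll1 .
\]
As $q\mid\gamma_{31}$, there are $O(1+y/q)$ such rows.
\end{proof}

Let $C_2,C_3$ be the Casimir operators of $G$ of orders two and three.

\begin{lem}\label{lem:gl3}
Let $E$ be smooth and compactly supported on $\Gamma_0(q)\backslash G$, with $\|E\|\le\mathcal N$ and $\|C_2E\|+\|C_3E\|\le X^{O(1)}\mathcal N$. If $a$ is admissible of type $(M,Y)$ and $\Omega$ is a fixed compact set, then
\[
\int_\Omega\Big|\sum_n\frac{a(n)}{\sqrt n}A_E(n;g)\Big|^2dg\lessapprox\Big(1+\frac Yq\Big)\mathcal N^2 .
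\]
\end{lem}

\begin{proof}
By the spectral decomposition of Langlands and the description of the residual spectrum \cite{MW}, $L^2(\Gamma_0(q)\backslash G)$ is the orthogonal sum of two parts. One consists of the constants and the Eisenstein series induced from characters of $\GL(2)\times\GL(1)$. These are not generic, so $A_E(n;\cdot)$ vanishes on that part. The other is a direct integral of representations $\pi$ that are cuspidal or induced from unitary cuspidal representations. Their conductors divide $q$ \cite{JPS}, and their archimedean parameters are polynomially bounded by the eigenvalues $c_2,c_3$ of $C_2,C_3$.

For $K=1,2,4,\dots$, let $E_K$ be the component of $E$ in the second part with $K\le1+|c_2|+|c_3|<2K$. Then $\|E_K\|\ll\mathcal N\min(1,X^{O(1)}/K)$. It therefore suffices to prove the bound for $E_K$, with $K^\epsilon\|E_K\|$ in place of $\mathcal N$.

For $p\nmid q$, let $T_p$ and $T_p^*$ be $p^{-1}$ times the Hecke operators attached to $\diag(p,p,1)$ and $\diag(p,1,1)$. They are adjoint. On $\pi$ they act by $\lambda_\pi(p)$ and $\overline{\lambda_\pi(p)}$, after passing to the contragredient if necessary. Define $A_E(n_1,n_2)$ like $A_E(n)=A_E(n,1)$, with the factor $n_1n_2$, the character $e(-n_1x_1-n_2x_2)$, and the matrix $\diag(n_1n_2,n_2,1)$ scaled to determinant one. Coefficients with non-integral indices are zero. The usual computation with upper triangular coset representatives \cite[\S6.4]{Go} gives, as functions of $g$,
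\[
A_{T_pE}(n)=A_E(pn)+A_E(n/p,p),\qquad A_{T_p^*E}(n)=A_E(n,p)+A_E(n/p).
\]
Hence
\[
A_E(pn)=A_{T_pE}(n)-A_{T_p^*E}(n/p)+A_E(n/p^2).
\]
Put $T_m=\prod_{p\mid m}T_p$ for squarefree $m$. In the definition of $a$, separate $m_0=(m,q)$ and apply the last identity at the other primes dividing $m$. We obtain
\[
\Big|\sum_n\frac{a(n)}{\sqrt n}A_{E_K}(n)\Big|\le\sum_{m_0\mid q}\ \sumb_{\substack{d_1,d_2\le2Y\\(d_1d_2,q)=1}}\frac1{d_1d_2^{3/2}}\Big|\sum_\ell\frac{b(d_1d_2^2\ell)}{\sqrt{m_0\ell}}A_{\mathcal MT_{d_1}^*E_K}(m_0\ell)\Big|,
\]
where
\[
\mathcal M=\sum_{(m,d_0d_1d_2q)=1}\frac{\mu(m)}{m^{1/2-it}}W_1\Big(\frac{m_0d_1d_2m}M\Big)T_m .
\]
By Lemma \ref{lem:GRH}, $\mathcal M$ has norm $\lessapprox K^\epsilon$ on this part of the spectrum. By Cauchy's inequality and Lemma \ref{lem:RS}, the sum over $\ell$ has norm
\[
\lessapprox K^\epsilon m_0^{-1/2}(1+m_0Y/q)^{1/2}\|T_{d_1}^*E_K\|
\]
in $L^2(\Omega)$. Finally, Lemma \ref{lem:GRH} gives $\sum^\flat_{d_1}d_1^{-1}\|T_{d_1}^*E_K\|^2\lessapprox K^\epsilon\|E_K\|^2$. Cauchy's inequality in $d_1$ completes the proof.
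\end{proof}

We now construct the functions to which this lemma will be applied. Let $H>0$, let $s\le Z$, and put
\[
v(y)=u(y_1,0,y_3),\qquad t_H'=H^{-1/3}\diag(1,1,H).
\]
For a smooth compactly supported $F$ on $G$, define
\begin{equation}\label{eq:Eq}
E_q[F](g)=\sum_{\substack{\gamma\in\Gamma\\ sq\mid\gamma_{31},\ s\mid\gamma_{33}}}\int_{[0,1]^2}F(g^{-1}\gamma v(y)t_H')\,e(y_1)\,dy .
\end{equation}
This is a smooth compactly supported function on $\Gamma_0(sq)\backslash G$.

\begin{lem}\label{lem:norm}
Suppose that $|F|\le1$, and that the matrices in the support of $F$ have entries $\ll Z^{O(1)}$. Then
\[
\|E_q[F]\|^2\ll Z^{O(1)}(q+H)(H^{-1}+H^{-2}).
\]
\end{lem}

\begin{proof}
Let $\Gamma'=v(\Z^2)$ and $\Phi(h)=\int_{\R^2}F(hv(y)t_H')e(y_1)\,dy$. Then $\Phi(hv(y))=e(-y_1)\Phi(h)$, and \eqref{eq:Eq} is the sum of $\Phi(g^{-1}\gamma)$ over those $\gamma\in\Gamma/\Gamma'$ that satisfy the two congruences. Write $e_1$ for the first basis vector, and let $\mathcal C(g)$ be the set of first columns $\gamma e_1$ with $\Phi(g^{-1}\gamma)\ne0$.

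The cosets $\Gamma_0(sq)\gamma_0$ correspond, by their bottom rows, to points $\mathbf x\in\mathbb P^2(\Z/sq\Z)$. Let $\bar{\mathbf x}$ be the reduction of $\mathbf x$ modulo $s$. Then
\[
E_q[F](\gamma_0g)=\sum_{\mathbf v\in\mathcal C(g),\ sq\mid\mathbf x\mathbf v}\Phi_{\mathbf v,\bar{\mathbf x}}(g),\qquad
\Phi_{\mathbf v,\bar{\mathbf x}}(g)=\sum_{\substack{\gamma\in\Gamma/\Gamma',\ \gamma e_1=\mathbf v\\ \bar{\mathbf x}\gamma=[0:1:0]}}\Phi(g^{-1}\gamma).
\]
Let $\mathfrak n(\mathbf v,\mathbf v')$ be the number of $\mathbf x$ with $\mathbf x\mathbf v\equiv\mathbf x\mathbf v'\equiv0\pmod{sq}$. Expanding the square and using $2|zz'|\le|z|^2+|z'|^2$, we get
\begin{equation}\label{eq:two}
\|E_q[F]\|^2\le\Big(\sup_{g,\ \mathbf v\in\mathcal C(g)}\ \sum_{\mathbf v'\in\mathcal C(g)}\mathfrak n(\mathbf v,\mathbf v')\Big)\int_{\Gamma\backslash G}\sum_{\mathbf v,\bar{\mathbf x}}|\Phi_{\mathbf v,\bar{\mathbf x}}(g)|^2\,dg .
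\end{equation}

In the first factor we may translate by $\Gamma$, and so assume that $\mathbf v=e_1$ and that $g^{-1}v(y)t_H'$ lies in the support of $F$ for some $y$. Every $\mathbf v'\in\mathcal C(g)$ satisfies $H^{-1/3}g^{-1}\mathbf v'\ll Z^{O(1)}$. Hence $\diag(1,1,H^{-1})v(-y)\mathbf v'\ll Z^{O(1)}$. Thus $v_3'\ll Z^{O(1)}H$, and for each $v_3'$ there are $\ll Z^{O(1)}$ choices of $(v_1',v_2')$.

Put $d=(sq,v_2',v_3')$. A point counted by $\mathfrak n(e_1,\mathbf v')$ has the form $[0:x_2:x_3]$, and $[x_2:x_3]$ is determined modulo $sq/d$. So $\mathfrak n(e_1,\mathbf v')\le d\,\tau(sq)$, and the first factor in \eqref{eq:two} is
\[
\ll Z^{O(1)}\sum_{d\mid sq}d\Big(1+\frac Hd\Big)\ll Z^{O(1)}(q+H).
\]

The integral in \eqref{eq:two} unfolds to $\sum_{\gamma}\int_{G/\Gamma'}\Phi(h)\overline{\Phi(h\gamma)}\,dh$, where $\gamma$ runs over a subgroup of the lower right $\SL_2(\Z)$. Replacing $h$ by $hv(y)$ shows that only $\gamma=u(0,j,0)$ can contribute. Now $\int_{G/\Gamma'}|\Phi|\le\int_G|F|\ll Z^{O(1)}$, and
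\[
\sum_{j\in\Z}|\Phi(hu(0,j,0))|\le\sum_{j\in\Z}\int_{\R^2}|F(ht_H'u(y_1,Hj,Hy_3))|\,dy\ll Z^{O(1)}\Big(1+\frac1H\Big)\frac1H .
\]
This bounds the second factor and proves the lemma.
\end{proof}

\subsection{Terms involving the sign of the functional equation}

\begin{proof}[Proof of \eqref{eq:S1}]
Take $H=B/X$. For $n$ in the support of $a$ put $\beta=(nH)^{1/3}$. Since $MYH=B^3$, we have $B/2\le\beta\le2B$. With $F_0$ as in Lemma \ref{lem:test}, let
\[
F_\beta(h)=F_0(h)\Psi_1(\beta h_{33}/B),\qquad\Psi_1(x)=x^{-1/2}\Psi(x),
\]
and consider
\[
\mathcal T(n)=n\sum_{\substack{\gamma\in\Gamma\\ \gamma_{31}=0,\ s\mid\gamma_{33}}}\int_{[0,1]^5}F_\beta(t_nu(x)\gamma v(y)t_H')\,e(nx_1+x_2+y_1)\,dx\,dy .
\]

\emph{Step 1: evaluation of $\mathcal T(n)$.} Write $c_1=\gamma_{21}$, $c_2=\gamma_{32}$, $N=\gamma_{33}$ and $h=u(x)\gamma v(y)$. Note that
\begin{equation}\label{eq:scale}
t_nht_H'=\beta^{-1}\diag(n,1,1)\,h\,\diag(1,1,H).
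\end{equation}
The matrix $h$ has bottom row $(0,c_2,N)$, and
\[
h_{21}=c_1,\qquad h_{11}=\gamma_{11}+x_1c_1,\qquad h_{22}=\gamma_{22}+y_1c_1+x_2c_2 .
\]
In particular $\Psi_1$ is evaluated at $N/X$. This excludes $c_2=0$, which would force $N=\pm1$. If $c_1=0$, the top left entry of \eqref{eq:scale} has size $n/\beta\gg\sqrt X$, which is outside the support of $F_0$. So $c_1c_2\neq0$.

Fix $c_1,c_2,N$. The entry $\gamma_{13}$ is determined by $\det\gamma=1$, and it is an integer exactly when
\[
\gamma_{11}\gamma_{22}N-c_2\gamma_{11}\gamma_{23}-c_1N\gamma_{12}\equiv1\pmod{c_1c_2}.
\]
Let $\mathfrak m(\gamma_{11},\gamma_{22})$ be the number of solutions $(\gamma_{12}\bmod c_2,\ \gamma_{23}\bmod c_1)$. Shifting $\gamma_{12}$ or $\gamma_{23}$ shows that $\mathfrak m$ has period $c_1$ in $\gamma_{11}$, and both periods $c_1$ and $c_2$ in $\gamma_{22}$. We also have
\[
h_{12}=\gamma_{12}+x_3c_2+y_1\gamma_{11}+x_1(\gamma_{22}+y_1c_1),\qquad h_{23}=\gamma_{23}+y_3c_1+x_2N .
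\]
Unfold the integrals over $x_3,y_3$, and then those over $x_1,x_2$. The contribution of $c_1,c_2,N$ becomes
\begin{multline*}
\frac n{(c_1c_2)^2}\sum_{\substack{\gamma_{11}\bmod c_1\\ \gamma_{22}\bmod c_2}}\mathfrak m(\gamma_{11},\gamma_{22})\,e\Big(-\frac{n\gamma_{11}}{c_1}-\frac{\gamma_{22}}{c_2}\Big)\int_0^1e\Big(y_1\Big(1-\frac{c_1}{c_2}\Big)\Big)dy_1\\
\times\int_{\R^4}F_\beta(t_nht_H')\,e\Big(\frac{nh_{11}}{c_1}+\frac{h_{22}}{c_2}\Big)dh_{11}dh_{12}dh_{22}dh_{23},
\end{multline*}
where $h_{13}$ is determined by $\det h=1$. The sum over $\gamma_{22}$ vanishes unless $c_2\mid c_1$. The integral over $y_1$ then vanishes unless $c_1=c_2=c$. In that case $\mathfrak m=|c|$ if $\gamma_{11}\gamma_{22}N\equiv1\pmod c$, and $\mathfrak m=0$ otherwise. So $(c,N)=1$, and the double sum is $|c|S(n\overline N,1;|c|)$.

The substitution \eqref{eq:scale} multiplies the measure on $\R^4$ by $\beta^4/(n^2H)=\beta/n$. In the notation of Lemma \ref{lem:test}, the contribution is therefore
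\[
\frac{S(n\overline N,1;|c|)}{\beta|c|}\,\Psi_1\Big(\frac NX\Big)\,I\Big(\frac c\beta,\frac{HN}\beta\Big).
\]
Here $HN/\beta\in[\frac14,6]$ and $(c/\beta)^2HN/\beta=c^2N/n$. Summing over $N$ and both signs of $c$, we conclude from that lemma that
\begin{equation}\label{eq:ST}
\Sigma^1=\frac1{2\sqrt X}\sum_n\frac{a(n)}{\sqrt n}\,\beta\,\mathcal T(n)+O(1).
\end{equation}

\emph{Step 2: detecting $\gamma_{31}=0$.} Let $Q=10(1+\sqrt B)$ and $C_Q=\sum_qW(q/Q)\asymp Q$. Pairing each divisor with its complement, as in \cite{DFI}, gives
\[
1_{j=0}=\frac1{C_Q}\sum_{q\mid j}\Big(W\Big(\frac qQ\Big)-W\Big(\frac{|j|}{qQ}\Big)\Big)\qquad(j\in\Z).
\]
Extend the sum defining $\mathcal T(n)$ to $s\mid\gamma_{31}$, and insert this identity with $j=\gamma_{31}/s$. The bottom left entry of $t_nu(x)\gamma v(y)t_H'$ is $\gamma_{31}/\beta$. On the support of $F_0$ we thus have $|j|\le2B$, so only $q\le2Q$ occur. Put
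\[
F_{q,\beta}(h)=\frac\beta B\,F_\beta(h)\Big(W\Big(\frac qQ\Big)-W\Big(\frac{\beta|h_{31}|}{sqQ}\Big)\Big).
\]
Comparing with \eqref{eq:Eq}, after the substitution $u(x)\mapsto u(x)^{-1}$, we can write \eqref{eq:ST} as
\begin{equation}\label{eq:SA}
\Sigma^1=\frac B{2C_Q\sqrt X}\sum_{q\le2Q}\ \sum_n\frac{a(n)}{\sqrt n}A_{E_q[F_{q,\beta}]}(n;1)+O(1).
\end{equation}

\emph{Step 3: from the value at $g=1$ to an integral over $g$.} Fix $q$, and put $\Delta=2Q/q\ge1$, so that $\beta/(sqQ)\le\Delta$. For $\theta\in[0,1]^8$, let $g_\theta\in G$ be the scalar multiple of
\[
1+\frac1{10}\begin{pmatrix}\theta_1&\theta_2&\theta_3\\ \theta_4&\theta_5&\theta_6\\ \theta_7/\Delta&\theta_8/\Delta&0\end{pmatrix}
\]
with determinant one. The $g_\theta$ lie in a fixed compact set $\Omega$, and the image of $d\theta$ is at most $O(\Delta^2)$ times Haar measure. Up to the normalizing scalar,
\[
(g_\theta h)_{31}=h_{31}+\frac{\theta_7h_{11}+\theta_8h_{21}}{10\Delta}.
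\]
Thus, wherever $\beta(g_\theta h)_{31}/(sqQ)$ is bounded and $g_\theta h$ is in the support of $F_0$, its derivatives in $\theta$ and $\log\beta$ are $\ll Z^{O(1)}$. The same follows for the derivatives of $F_{q,\beta}(g_\theta h)$ of any fixed order, uniformly in $q$.

Fix a smooth $\omega$ with compact support in $(0,1)^8$ and integral one. Insert a redundant smooth cutoff to $\beta\asymp B$. Fourier expansion in $\theta$ and Mellin inversion in $\beta$ give
\[
\omega(\theta)F_{q,\beta}(g_\theta h)=\sum_{\mathbf k\in\Z^8}\int_\R F^{\mathbf k,z}(h)\,e(\mathbf k\cdot\theta)\beta^{iz}\,dz,\qquad F^{\mathbf k,z}\ll\frac{Z^{O(1)}}{(1+|\mathbf k|+|z|)^{10}} .
\]
The functions $F^{\mathbf k,z}$ do not depend on $n$, and they satisfy the support condition of Lemma \ref{lem:norm}. Their derivatives in $h$ of order at most three obey the same bound with an extra factor $X^{O(1)}$. Replace $h$ by $g_\theta^{-1}h$ and integrate over $\theta$. By \eqref{eq:Eq},
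\[
A_{E_q[F_{q,\beta}]}(n;1)=\sum_{\mathbf k}\int_\R\int_{[0,1]^8}A_{E_q[F^{\mathbf k,z}]}(n;g_\theta)\,e(\mathbf k\cdot\theta)(nH)^{iz/3}\,d\theta\,dz .
\]
Sum this against $a(n)/\sqrt n$, apply Cauchy's inequality in $\theta$, and use Lemma \ref{lem:gl3} for the sequence $a(n)n^{iz/3}$. The norms required there are bounded by Lemma \ref{lem:norm}, applied to $F^{\mathbf k,z}$ and its derivatives. The sum over $n$ in \eqref{eq:SA} is thus
\[
\ll Z^{O(1)}\Delta\Big(1+\frac Yq\Big)^{1/2}(q+H)^{1/2}(H^{-1/2}+H^{-1}).
\]
Since $BX^{-1/2}(H^{-1/2}+H^{-1})=\sqrt B+\sqrt X$, we obtain
\begin{align*}
\Sigma^1&\ll Z^{O(1)}(B+X)^{1/2}\sum_{q\le2Q}\frac1q\Big(1+\frac Yq\Big)^{1/2}(q+H)^{1/2}\\
&\ll Z^{O(1)}(B+X)^{1/2}\Big(Q^{1/2}+\sqrt{Y(1+H)}\Big).
\end{align*}
As $1+H=(B+X)/X$, this gives \eqref{eq:S1}.
\end{proof}

\subsection{Newforms, and the average of the ratios}

\begin{proof}[Proof of Proposition \ref{prop:key}]
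We may assume $\delta<1/2$. Let $Z=X^{\eta_0}$. In the notation of Appendix \ref{ap:Pet}, put $\mathcal L_a(h)=\sum_na(n)a_h(n)n^{-1/2}$. For every level $N$, squarefree or not, \eqref{eq:lsmu} gives
\begin{equation}\label{eq:indiv}
\mathcal L_a(h)\lessapprox(1+Y/N)^{1/2}\|h\|\qquad(h\in S_k(N)).
\end{equation}
Let $O_N^\nu=P_N^\nu-1_{\nu=0}\,e(z)$. By Lemma \ref{lem:new}, the summand at level $N$ in the proposition is
\[
\sum_{LN_1=N}\frac{\mu(L)}L\sum_{r\mid L^\infty}\frac{\pm1}{\sqrt r}\,\mathcal L_a\big(\mathcal V_{L'}T_rO_{N_1}^\nu\big).
\]
Applying $\mathcal V_{L'}$ amounts to replacing $a(n)$ by $a(L'n)$. By \eqref{eq:indiv} and Deligne's bound $\|T_r\|\le\tau(r)$, the last factor is $\lessapprox\tau(r)L^{1/2}$. (The term $e(z)$ contributes only $a(L'r)/\sqrt r$.) So the terms with $Lr>Z$ contribute in total
\[
\lessapprox X\sum_LL^{-3/2}\sum_{r\mid L^\infty}\frac{\tau(r)}{\sqrt r}\Big(\frac{Lr}Z\Big)^{1/3}\ll XZ^{-1/3}.
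\]

Now let $Lr\le Z$. By the formula for $T_r$, we have $r^{-1/2}\mathcal L_a(\mathcal V_{L'}T_rh)=\sum_{j\mid r}j^{-1}\mathcal L_{a_j}(h)$, where $a_j$ is supported on multiples of $r/j$ and $a_j(nr/j)=a(L'jn)$. Each $a_j$ is a sum of $O(X^\epsilon)$ admissible sequences $a'$ of types $(M',Y')$ with $M'\le M$ and $Y'\le ZY$. The sum of $1/L$ over these $L,r$ is $O(X^\epsilon)$. It therefore suffices to save a power of $X$ in
\[
\sumb_{\substack{X/L<N_1\le X'/L\\(N_1,dL)=1}}\ \sum_n\frac{a'(n)}{\sqrt n}K_{N_1}^\nu(n;J_{k-1}).
\]
By \eqref{eq:indiv}, the inner sum is $\lessapprox1$ for every integer $N_1\asymp X/L$. We make three changes.

First, we replace the interval by a smooth weight $\Psi(N_1L/X)$ as in Proposition \ref{prop:geom}. The error is $\lessapprox X/Z$.

Second, we write the indicator of the two conditions on $N_1$ as $\sum_{s\mid N_1}\vartheta(s)$. Here $\vartheta$ is multiplicative, equal to $-1$ at $p$ for $p\mid dL$ and at $p^2$ for $p\nmid dL$, and zero at other prime powers. Since $\sum|\vartheta(s)|s^{-2/3}\ll X^\epsilon$, we may discard $s>Z$ with an error $\lessapprox XZ^{-1/3}$.

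Third, we replace $J_{k-1}$ by $J^\sharp$. The difference is supported in $x\le4\pi/Z$. Applying \eqref{eq:gl2} to its dyadic pieces shows that the error is $\lessapprox XZ^{-1/2}$.

By Proposition \ref{prop:geom}, with $X/L$ in place of $X$, what remains is
\[
\ll Z^{O(1)}\big(X^{1-\delta/2}+X^{7/8}\big)\quad(\nu=0),\qquad\ll Z^{O(1)}\big(X^{1-3\delta/8}+X^{1-\delta/2}\big)\quad(\nu=1).
\]
We finish by taking $\eta_0$ small in terms of $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ratios}]
Write $\alpha_0=\Re\alpha$. Any error $O(X^{1-4\kappa+O(\kappa^2)+\epsilon})$ is acceptable. Put $\mathcal W_f=1$ if $\iota=0$, and
\[
\mathcal W_f=\frac1{\zeta(2)}\sum_{(j,N)=1}\sum_h\frac{\lambda_f(h^2)}{hj^2}V\Big(\frac{hj^2}{X^{10\kappa}}\Big)\qquad\text{if }\iota=1 .
\]
By \eqref{eq:weights} and a contour shift, $w_f=\omega_f(\mathcal W_f+O(X^{-5\kappa+\epsilon}))$. Each ratio is $O(X^{\kappa+O(\kappa^2)+\epsilon})$, so we may replace $w_f$ by $\omega_f\mathcal W_f$.

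Write $1/L(s,f)=\sum\mu_f(m)m^{-s}$. For $M,Y\in\{1,2,4,\dots\}$ put
\[
\mathcal A_f(\alpha;Y)=\sum_\ell\frac{\lambda_f(\ell)}{\ell^{1/2+\alpha}}W\Big(\frac\ell Y\Big),\qquad
\mathcal B_f(M)=\sum_m\frac{\mu_f(m)}{m^{1/2+\gamma}}W\Big(\frac mM\Big).
\]
By GRH,
\begin{equation}\label{eq:AB}
\mathcal A_f(\alpha;Y)\ll Y^{-\alpha_0}(XY(1+|\alpha|))^\epsilon,\qquad\mathcal B_f(M)\ll M^{-\kappa}(XM)^\epsilon,
\end{equation}
and $\sum_M\mathcal B_f(M)=1/L(\foh+\gamma,f)$. Let $x\asymp X^{2/3+30\kappa}$ be a power of $2$. Mellin inversion and \eqref{eq:fe} give the approximate functional equation
\[
L(\foh+\alpha,f)=\sum_{Y\le x}\mathcal A_f(\alpha;Y)-\frac{\epsilon_f}{2\pi i}\sum_Y\int_{(c)}\cX_N(\foh+\alpha+z)\mathcal A_f(-\alpha-z;Y)\widetilde V(z)x^z\,dz,
\]
where any $c<0$ may be used for each $Y$. Taking $c$ very negative shows that $Y>X^{1+3\kappa}/x$ is negligible in the second sum. For the other $Y$ we take $c=-1/\log X$. We multiply by $\omega_f\mathcal W_f\sum_M\mathcal B_f(M)$ and sum over $f$ and $N$.

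Call a term \emph{long} if $MY>X^{4-\delta/2}$ in the first sum, or $MY>X^{11/3-\delta/2}$ in the second. By \eqref{eq:AB}, the long terms contribute
\[
\ll X^{1+\delta\kappa/2+O(\kappa^2)+\epsilon}\Big(X^{-4\kappa}X^{\frac23(\kappa-\alpha_0)}+X^{-\alpha_0}X^{-\frac{11}3\kappa}X^{\frac13(\kappa+\alpha_0)}\Big).
\]
Both terms in the bracket equal $X^{-\frac{10}3\kappa-\frac23\alpha_0}$, so this is acceptable for small $\kappa$.

For the other terms, recall that $\mu_f(md_1^2)=\mu(m)\lambda_f(m)$ if $md_1$ is squarefree and $(d_1,N)=1$, and that $\mu_f$ vanishes elsewhere. Use \eqref{eq:hecke} to multiply out $\mathcal W_f\mathcal A_f$, and then its product with $\mathcal B_f$. The result is a linear combination of expressions
\[
1_{(N,d)=1}\sum_n\frac{a(n)\lambda_f(n)}{\sqrt n},
\]
where $a$ is admissible of a type $(M',Y')$ with $M'\le M$ and $Y'\le4X^{20\kappa}Y$. The coefficients, $d$ and $a$ do not depend on $N$ or $f$. The variable $d_1$ and the common divisor $d_2$ in the second multiplication carry the weight $1/(d_1d_2)$, so the absolute values of the coefficients sum to at most $X^{O(\kappa)}$.

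For small $\kappa$, Proposition \ref{prop:key} applies with $\delta/4$ in place of $\delta$, taking $\nu=0$ for the first sum and $\nu=1$ for the second. We remove the factor $\cX_N$ by partial summation. Up to an acceptable error $O(X^{1-\eta+O(\kappa)})$, the terms that are not long therefore give
\[
\sumb_{X<N\le X'}\ \sum_{Y\le x,\ MY\le X^{4-\delta/2}}\EE_N[\mathcal W\mathcal A(\alpha;Y)\mathcal B(M)].
\]
By Mellin inversion, Lemma \ref{lem:Q} and the Riemann Hypothesis, each summand is $\ll Y^{-\alpha_0-1/8}M^{-\kappa}(XM)^\epsilon$. So we may complete the sums over $M$ and $Y$ with an acceptable error. The same contour shifts show that the completed sum is $\cQ_N(\alpha,\gamma)$ if $\iota=0$, and
\[
\frac1{2\pi i}\int_{(1)}\cQ_N(\alpha,\gamma;1+z)\widetilde V(z)X^{10\kappa z}\,dz=\cQ_N(\alpha,\gamma)+O(X^{-5\kappa+\epsilon})
\]
if $\iota=1$.
\end{proof}

\appendix

\section{Petersson Formula}\label{ap:Pet}

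Write $h\in S_k(N)$ as $\sum a_h(n)n^{(k-1)/2}e(nz)$, and put $\|h\|^2=(4\pi)^{k-1}(h,h)_N/\Gamma(k-1)$. The Fricke involution $h^\dagger(z)=i^kN^{-k/2}z^{-k}h(-1/(Nz))$ is unitary, and $f^\dagger=\epsilon_ff$ for newforms. Let $P_N^0=\sum_h\overline{a_h(1)}h$, the sum being over an orthonormal basis, and let $P_N^1=(P_N^0)^\dagger$. The Petersson formula at the cusps $\infty$ and $0$ (see \cite{DI}) says that for $N>1$ the $n$th coefficients of $P_N^0$ and $P_N^1$ are
\[
1_{n=1}+2\pi i^kK_N^0(n;J_{k-1})\qquad\text{and}\qquad2\pi K_N^1(n;J_{k-1}).
\]
By Weil's bound, $\|P_N^\nu\|^2=a_{P_N^0}(1)\ll1$. Define operators on Fourier series by
\[
a_{\mathcal V_Lh}(n)=\sqrt L\,a_h(n/L),\qquad a_{T_rh}(n)=\sum_{j\mid(n,r)}a_h(nr/j^2).
\]
The following variant of \cite[Proposition 2.8]{ILS} covers all coefficients, including those with index not coprime to $N$.

\begin{lem}\label{lem:new}
For squarefree $N$ and $\nu\in\{0,1\}$,
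\[
\sum_{f\in H_k^\star(N)}\omega_f\epsilon_f^\nu f=\sum_{LN_1=N}\frac{\mu(L)}L\sum_{r\mid L^\infty}\frac{(-1)^{\Omega(r)}}{\sqrt r}\,\mathcal V_{L'}T_rP_{N_1}^\nu,
\]
where $\Omega(r)=\sum_pv_p(r)$, and $L'$ is the product of the primes $p\mid L$ with $v_p(r)+\nu$ odd. If $\nu=0$ and each $P_{N_1}^0$ is replaced by $e(z)$, the $n$th coefficient of the right side becomes $\EE_N\lambda(n)$.
\end{lem}

\begin{proof}
Let $N=LN_1$, $f\in H_k^\star(N_1)$ and $x_p=\lambda_f(p)\sqrt p/(p+1)$. By \cite[Lemma 2.4]{ILS}, the Gram matrix of the forms $\mathcal V_jf$, $j\mid L$, at level $N$ is $\omega_f^{-1}\bigotimes_{p\mid L}(p+1)\big(\begin{smallmatrix}1&x_p\\x_p&1\end{smallmatrix}\big)$. The projection of $P_N^0$ to their span is therefore
\[
\omega_f\prod_{p\mid L}\frac{1-x_p\mathcal V_p}{(p+1)(1-x_p^2)}\,f .
\]
Since $(\mathcal V_jf)^\dagger=\epsilon_f\mathcal V_{L/j}f$, the projection of $P_N^1$ is the same with the factor $\epsilon_f$ and the numerators $\mathcal V_p-x_p$. The Hecke relations give
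\[
\frac1{(p+1)(1-x_p^2)}=\frac1p\sum_{j\text{ even}}\frac{\lambda_f(p^j)}{p^{j/2}},\qquad
\frac{x_p}{(p+1)(1-x_p^2)}=\frac1p\sum_{j\text{ odd}}\frac{\lambda_f(p^j)}{p^{j/2}} .
\]
Thus $P_N^\nu=\sum_{LN_1=N}\mathsf R_L\sum_{f\in H_k^\star(N_1)}\omega_f\epsilon_f^\nu f$, where $\mathsf R_L=L^{-1}\sum_{r\mid L^\infty}(-1)^{\Omega(r)}r^{-1/2}\mathcal V_{L'}T_r$ is multiplicative in $L$. M\"obius inversion gives the first claim.

The second claim can be checked one prime $p\mid N$ at a time. The coefficient of $(1-\mathsf R_p)e(z)$ is $1-1/p$ at $1$, and zero at odd powers of $p$. At $p^{2j}$ with $j\ge1$ it is $-p^{-1}(p^{-j}-p^{1-j})=(1-1/p)p^{-j}$.
\end{proof}

\section{Bounds from GRH}\label{ap:GRH}

Let $\pi$ be a unitary cuspidal representation of degree at most three, with analytic conductor $\mathfrak c\ge2$. Its local roots at $p$ are at most $p^{1/2}$ in modulus \cite{JS}. Littlewood's argument \cite[\S14.2]{Ti} needs only this, the functional equation and GRH, and gives
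\begin{equation}\label{eq:litt}
L(s,\pi)^{\pm1}\ll(\mathfrak c|s|)^\epsilon\qquad(\Re s\ge\foh+\epsilon).
\end{equation}
When $L(s,\pi)$ has a pole, we use this only for the reciprocal or away from the pole. We do not assume the Ramanujan conjecture. In its place we use Li's bound $L(1+\epsilon,\pi\times\widetilde\pi)\ll_\epsilon\mathfrak c^\epsilon$ \cite[Theorem 2]{Li}. The logarithm of this $L$-function has non-negative coefficients, so for all $\epsilon,\epsilon'>0$,
\begin{equation}\label{eq:li}
\sum_{p\text{ unramified}}\frac{|\lambda_\pi(p)|^2}{p^{1+\epsilon}}\le\epsilon'\log\mathfrak c+O_{\epsilon,\epsilon'}(1).
\end{equation}

\begin{lem}\label{lem:GRH}
Let $\pi$ be an isobaric sum of unitary cuspidal representations, of total degree at most three and analytic conductor $\mathfrak c$. Let $D$ be divisible by all ramified primes, let $M\ge1/2$, and let $W_1$ be as in \S\ref{sec:NT}. Then
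\[
\sum_{(m,D)=1}\frac{\mu(m)\lambda_\pi(m)}{m^{1/2-it}}W_1\Big(\frac mM\Big)\ll(\mathfrak cDM(1+|t|))^\epsilon,\qquad
\sumb_{\substack{m\le M\\(m,D)=1}}\frac{|\lambda_\pi(m)|^2}m\ll(\mathfrak cM)^\epsilon .
\]
\end{lem}

\begin{proof}
The bounds \eqref{eq:litt} and \eqref{eq:li} extend to isobaric sums. The second sum is at most $M^\epsilon\exp(\sum_{p\nmid D}|\lambda_\pi(p)|^2p^{-1-\epsilon})$, which proves the second claim.

At an unramified prime the local roots are permuted by $z\mapsto1/\overline z$. The coefficients of the polynomial $L_p(s,\pi)^{-1}$ are therefore $O(1+|\lambda_\pi(p)|)$. For $\Re s\ge\foh+\epsilon$ it follows that
\[
(1-\lambda_\pi(p)p^{-s})L_p(s,\pi)=1+O_\epsilon\big((1+|\lambda_\pi(p)|^2)p^{-1-2\epsilon}\big).
\]
By \eqref{eq:litt} and \eqref{eq:li}, $\prod_{p\nmid D}(1-\lambda_\pi(p)p^{-s})$ is holomorphic and $O((\mathfrak cD|s|)^\epsilon)$ there. Mellin inversion gives the first claim.
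\end{proof}

\section{A test function on $\SL_3(\R)$}

For $\xi\neq0$ and a function $F_0$ on $G$, put
\[
I(\xi,z)=\frac1{\xi^2}\int_{\R^4}F_0\begin{pmatrix}h_{11}&h_{12}&h_{13}\\ \xi&h_{22}&h_{23}\\0&\xi&z\end{pmatrix}e\Big(\frac{h_{11}+h_{22}}\xi\Big)dh_{11}dh_{12}dh_{22}dh_{23},
\]
where $h_{13}$ is determined by the determinant.

\begin{lem}\label{lem:test}
There is a smooth $F_0$, supported on matrices with $|h_{31}|\le1$ and with entries $\ll Z^{O(1)}$, whose derivatives of order $j$ are $\ll_jZ^{O_j(1)}$, such that for every $A$
\[
I(\xi,z)=J^\sharp\Big(\frac{4\pi}{|\xi|\sqrt z}\Big)+O_A(Z^{-A})\qquad(\xi\ne0,\ \tfrac14\le z\le6).
\]
\end{lem}

\begin{proof}
Fix a smooth $\omega$ supported in $[-1,1]$ with integral one. For $g=\big(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\big)\in\SL_2(\R)$, acting by fractional linear transformations, let
\[
F_1(g)=\frac{e^{2\pi}}{2\pi i^k}\,\omega(\Re\,g(i))\,\frac{e(-g(-i))}{(d-ic)^k}.
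\]
For $c\ne0$ we have $g(-i)=a/c-1/(c(d-ic))$. Integrating over $a$ first,
\begin{equation}\label{eq:schl}
\frac1{|c|}\iint F_1(g)\,e\Big(\frac{a+d}c\Big)\mathrm da\,\mathrm dd
=\frac{e^{2\pi}}{2\pi i^k}\int_\R e\Big(\frac dc+\frac1{c(d-ic)}\Big)\frac{\mathrm dd}{(d-ic)^k}=J_{k-1}\Big(\frac{4\pi}{|c|}\Big).
\end{equation}
For $c>0$, the last step is the formula $J_{k-1}(x)=\frac1{2\pi i}\int_{(c)}e^{x(w-1/w)/2}w^{-k}\,dw$ \cite[\S6.2]{Wa}, with $w=c+id$. For $c<0$, use $F_1(-g)=F_1(g)$.

Put $\rho=c^2+d^2$ and
\[
F_2(g)=F_1(g)\,V(|c|/Z)\,V(|d|/Z^2)\,V(1/(Z\rho)).
\]
By the Iwasawa decomposition, the support and the derivatives of $F_2$ are polynomially bounded in $Z$. The first cutoff turns $J_{k-1}$ into $J^\sharp$ in \eqref{eq:schl}, and restricts us to $|c|\le2Z$. The third matters only for $\rho\le1/Z$, where the middle integrand has modulus $\rho^{-k/2}e^{-2\pi/\rho}\ll e^{-Z}$. The second matters only for $|d|\ge Z^2$. There that integrand is $e((d+1/d)/c)$ times the amplitude $e\big(i/(d(d-ic))\big)(d-ic)^{-k}$, and each integration by parts gains a factor $|c/d|\ll1/Z$. Hence, with $F_2$ in place of $F_1$, the left side of \eqref{eq:schl} is $J^\sharp(4\pi/|c|)+O_A(Z^{-A})$, uniformly in $c\neq0$.

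For $h\in G$ with $z=h_{33}>0$, the matrix $h^\circ=(h_{ij}-h_{i3}h_{3j}/z)_{i,j\le2}$ has determinant $1/z$. Fix a smooth $\omega_1$ supported in $[\frac18,8]$ and equal to $1$ on $[\frac14,6]$, and put
\[
F_0(h)=z^{3/2}\omega_1(z)\,F_2(\sqrt z\,h^\circ)\,\omega(h_{13})\,\omega(h_{23})\,e(-h_{23}/z)\,V(2|h_{31}|)\,V(|h_{32}|/Z^2).
\]
This has the stated support and derivatives. In $I(\xi,z)$, take as new variables $h_{13}$, $h_{23}$ and the diagonal entries $a,d$ of $\sqrt z\,h^\circ$. The Jacobian is $|\xi|/z^2$, and the exponential becomes $e((a+d)/c)\,e(h_{23}/z)$ with $c=\xi\sqrt z$. Integrating over $h_{13}$ and $h_{23}$ leaves the left side of \eqref{eq:schl} for $F_2$.
\end{proof}

\end{document}
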